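\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title{\textbf{A local product formula for edge colourings\\ of isoradial lattices}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The number $Z$ of $q$-edge-colourings of a regular graph of degree $q$ is a coefficient of the $q$th power of the dimer generating function, and on the plane or torus it can be represented by non-Gaussian Grassmann integrals. We evaluate $Z$, to leading exponential order, on every bipartite isoradial graph whose rhombus half-angles are multiples of $\pi/q$, where an edge of half-angle $\pi m/q$ carries $m$ colours. The answer is a product over the edges of explicit gamma-function factors that depend only on $m$ and $q$. The graph need not be periodic. The error bound is uniform in the graph, and it survives closing up the boundary on a surface of any genus. Examples include a six-colour problem on the 4-6-12 lattice and a five-colour problem on the Penrose tiling. The formula also explains Fj{\ae}restad's observation that several known growth rates are values of a single function, and it identifies the hypothesis that fails for the 4-8 lattice.
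\end{abstract}

\section{Introduction}

In some lattice models the free energy on an irregular planar graph is a sum of local terms. Baxter introduced this idea for $Z$-invariant models \cite{baxter78}. For dimers on bipartite isoradial graphs there is such a formula, with one term for each edge, due to Kenyon \cite{kenyon} and de Tili\`ere \cite{tiliere}. Its derivation uses the fact that dimers are free fermions.

Edge colourings are an interacting relative of the dimer problem. Fj{\ae}restad \cite{jof11} showed that the number $Z$ of $q$-edge-colourings of a graph of degree $q$ can be extracted from the $q$th power of the dimer generating function. He deduced Grassmann integrals with quartic actions for planar and toroidal graphs, and evaluated them numerically on narrow tori. Bethe ansatz calculations give the growth rate per vertex, $W=\lim_{N\to\infty}Z^{1/N}$, for the honeycomb lattice \cite{baxter70} and the square lattice \cite{dcn,jzj}. The 4-8 and 3-12 lattices were solved in Ref.~\cite{jof10}. It was noticed in Ref.~\cite{jof11} that the honeycomb, square, 3-12 and one-dimensional lattices all obey
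\be
W^{\nu}=\frac{\Gamma(1/q)}{\Gamma(1-1/q)\,\Gamma(2/q)},
\label{unif}
\ee
with $\nu$ the number of sites per unit cell, while the 4-8 lattice does not. A derivation valid for a whole class of lattices was left as an open problem.

In this paper we evaluate $Z$ on such a class. We allow an edge $e$ to carry several colours, say $m_e$. These are the colourings of multiwebs studied in Ref.~\cite{dks}. The class consists of the bipartite planar lattices whose faces satisfy a flatness condition. It contains all bipartite isoradial graphs with half-angles $\pi m_e/q$, periodic or not. Our main result, stated precisely in Eq.~(\ref{main}), is that up to a subextensive correction to $\log Z$,
\be
Z\approx\prod_e g(m_e),\qquad
g(m)=\left[\frac{q}{(2\pi)^{q-1}}\right]^{m/q}\prod_{j=1}^{m}\Gamma\Big(\frac jq\Big)\,\Gamma\Big(\frac{q+1-j}{q}\Big).
\label{g}
\ee
To our knowledge no local formula of this kind was known for edge colourings.

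The proof has three ingredients. First, cutting an edge changes $Z$ by a bounded factor; this is a counting version of K\"onig's alternating-path argument \cite{konig}. Second, $Z$ is invariant under the square move on a flat face. This is the one-term case of the square-switch relation for webs \cite{ckm}, which for four colours also appears in Ref.~\cite{pyl}. Together with Postnikov's classification of planar bicoloured graphs \cite{postnikov}, these two facts reduce every flat lattice to a few honeycomb lattices. Third, we solve those honeycomb lattices. Here we use the inversion relations \cite{stroganov} for an upper bound and the nested Bethe ansatz \cite{sutherland} for a lower bound, with no assumption about analyticity or about the nature of the ground state. The two substantial results that we quote without proof are Postnikov's theorem and a theorem of Mukhin, Tarasov and Varchenko \cite{mtv}.

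Sec.~\ref{flat} states the result and develops the first two ingredients. Sec.~\ref{hc} treats homogeneous honeycomb lattices, with the Bethe ansatz part deferred to Appendix~\ref{bethe}. Sec.~\ref{general} completes the proof. Applications are given in Sec.~\ref{appl} and concluding remarks in Sec.~\ref{remarks}.

\section{Colourings of flat lattices}
\label{flat}

\subsection{Definitions and main result}
\label{defs}

Let $H$ be a finite bipartite graph with black and white vertices. Some of its edges may be \emph{legs}, which have only one end. Each edge has a multiplicity $1\le m_e\le q-1$, and the multiplicities sum to $q$ at every vertex. A colouring gives each edge a set of $m_e$ colours from $\{1,\dots,q\}$, in such a way that every colour occurs exactly once at each vertex. Let $Z(H)$ be the number of colourings. If each $e$ is replaced by $m_e$ parallel edges, the resulting multigraph has $Z\prod_e m_e!$ ordinary $q$-edge-colourings.

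When $H$ is planar and has no legs, the derivation in Ref.~\cite{jof11} carries over to give
\be
Z=\prod_e\frac{1}{m_e!}\frac{\partial^{m_e}}{\partial w_e^{m_e}}\,{\cal Z}^q
=\Bigg|\int[d\bar\psi\,d\psi]\prod_{e=(b,b')}\frac{1}{m_e!}\Big(\sum_{c=1}^q\bar\psi^{(c)}_b\psi^{(c)}_{b'}\Big)^{m_e}\Bigg|.
\label{grass}
\ee
Here ${\cal Z}$ is the dimer generating function with weights $w_e$, and $b$ and $b'$ are the black and white ends of $e$. We will determine the growth of this integral by working with the colourings themselves.

In a plane graph, assign the angle $\pi(q-m-m')/q$ to a corner between consecutive edges of multiplicities $m$ and $m'$. Call a face $f$ \emph{flat} if its angles sum to $2\pi$, that is, if
\be
\sum_{e\in f}\Big(1-\frac{2m_e}{q}\Big)=2 .
\label{flatness}
\ee
A \emph{flat lattice} is an infinite connected bipartite graph with multiplicities as above, embedded locally finitely in the plane, in which all degrees are at least 3 and all faces are bounded and flat.

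The name has a geometric meaning. Replace each vertex by a polygon inscribed in a unit circle, with sides subtending the arcs $2\pi m_e/q$. The interior angles of this polygon are the angles just defined. Gluing the polygons along the edges gives a complete, simply connected flat surface, which is the Euclidean plane. A flat lattice is therefore dual to a tiling of the plane by convex polygons from a finite list. Placing the vertices at the centres of the circles makes it isoradial, with rhombus half-angles $\theta_e=\pi m_e/q$ (we also allow $\theta_e\ge\pi/2$). Conversely, every bipartite isoradial graph whose half-angles are multiples of $\pi/q$ is a flat lattice.

With $g$ as in Eq.~(\ref{g}), define
\be
\Phi(H)=\frac12\sum_{v}\sum_{e\ni v}\log g(m_e),\qquad \Delta(H)=\log Z(H)-\Phi(H).
\ee
Thus $e^{\Phi}$ contains one factor $g(m_e)$ for each edge with two ends, and its square root for each leg. From Gauss's formula $\prod_{j=1}^q\Gamma(j/q)=(2\pi)^{(q-1)/2}q^{-1/2}$ we get
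\be
g(m)\,g(q-m)=1,\qquad
g(1)\,g(m)\,g(q-1-m)=\frac{\Gamma(1/q)}{\Gamma(1-m/q)\,\Gamma((m+1)/q)} .
\label{gid}
\ee

A finite set $A$ of vertices of a lattice defines a graph whose legs are the edges $\partial A$ leaving $A$. The main result of this paper is the following. \emph{For each $q\geq3$ there is a constant $C_q$ such that, for every flat lattice and every finite set $A$ of its vertices,}
\be
\big|\log Z(A)-\Phi(A)\big|\le C_q\,|A|^{18/19}\,|\partial A|^{1/19}.
\label{main}
\ee
\emph{The same bound holds for any bipartite graph obtained from $A$ by joining legs of equal multiplicity in pairs, whatever its genus.}

The constants implied by $O(\cdot)$ below depend only on $q$, unless stated otherwise.

\subsection{Cutting an edge}
\label{cutting}

Let $H'$ be obtained from $H$ by cutting an edge of multiplicity $m$ into two legs. We claim that
\be
Z(H)\le Z(H')\le\binom qm^2 Z(H).
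\label{cut}
\ee
The colourings of $H$ are the colourings of $H'$ in which the new legs carry equal sets, which gives the first inequality.

For the second, fix the set $S$ on the leg at the black end and the set $T\ne S$ on the leg at the white end. Fix also $c\in S\setminus T$ and $c'\in T\setminus S$. Given a colouring, start on the first leg and follow the path along which $c$ and $c'$ alternate. Each colour occurs once at each vertex, so the path never revisits a vertex and must end on a leg. It leaves black vertices along $c'$ and white vertices along $c$. Since $c'\notin S$ and $c\notin T$, it ends on neither of the new legs. Exchanging $c$ and $c'$ along the path is therefore an injective map that replaces $c$ by $c'$ in $S$ and leaves $T$ unchanged. By iteration, the pair $(S,T)$ occurs in no more colourings than the pair $(T,T)$, and so in at most $Z(H)$. Summing over the pairs proves Eq.~(\ref{cut}).

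Cutting does not change $\Phi$. Hence $\Delta$, which is additive over components, changes by $O(1)$ when an edge is cut or a vertex is deleted. In particular, $\Delta$ is at most of the order of the number of vertices.

We will use this repeatedly in the following form. Let $H$ have $O(N)$ vertices, and let $P=O(N)$ and $0<\eta\le1$. Suppose that for each $\ell$ above some constant, $H$ can be divided into cells that have $O(\ell^2)$ vertices and are joined to other cells by $O(\ell)$ edges. Suppose that $O(N/\ell^2)$ cells have $\Delta=O(\ell^{2-\eta})$ and that the remaining cells number $O(P)$. Then $\Delta(H)=O(N\ell^{-\eta}+P\ell^2)$. Taking $\ell$ of order $(N/P)^{1/(2+\eta)}$ gives
\be
\Delta(H)=O\big(N\,(P/N)^{\eta/(2+\eta)}\big).
\label{coarse}
\ee

\subsection{Local moves}
\label{moves}

It is convenient to allow an edge between two black, or two white, vertices. Such an edge is shorthand for a path through a bivalent vertex of the opposite type. Its two ends carry complementary sets, of sizes $m$ and $q-m$. Bivalent vertices have zero angles, and by Eq.~(\ref{gid}) they do not contribute to $\Phi$.

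Consider parallel lines, called levels, with level $i$ carrying a set $S_i$ of colours. Let the operator $E_i^{(r)}$ transfer $r$ colours from $S_{i+1}\setminus S_i$ to $S_i$ in all possible ways. Let $F_i^{(d)}$ transfer $d$ colours in the opposite direction. Draw a transfer as a rung, with a white vertex at the giving end and a black vertex at the receiving end. At each vertex, replace the larger of the two adjacent level sets by its complement. The three sets at the vertex then partition the colours. A product of such operators thus counts the colourings of a graph, which we call a ladder.

For $i\ne j$ the operators $E_i^{(r)}$ and $F_j^{(d)}$ clearly commute, even if the set transferred by one of them is prescribed. Moreover,
\be
E_i^{(r)}F_i^{(d)}=F_i^{(d)}E_i^{(r)}\qquad\mbox{on states with }|S_i|-|S_{i+1}|=d-r .
\label{EF}
\ee
To see this, fix the initial and final states, and let $k$ be the number of colours that cross and come back. These can be chosen in $\binom{|S_i\setminus S_{i+1}|-d+k}{k}$ ways if $F$ acts first, and in $\binom{|S_{i+1}\setminus S_i|-r+k}{k}$ ways if $E$ acts first. The two numbers agree under the stated condition.

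Now write $|S_i|=\beta_i-\alpha_i$ with integer labels $\alpha_i,\beta_i$. If $\beta_i<\beta_{i+1}$, the rung $s_i=E_i^{(\beta_{i+1}-\beta_i)}$ exchanges these two labels. If $\alpha_i<\alpha_{i+1}$, the rung $t_i=F_i^{(\alpha_{i+1}-\alpha_i)}$ exchanges those two. The condition in Eq.~(\ref{EF}) then holds automatically, so
\be
s_i\,t_j=t_j\,s_i\qquad\mbox{for all }i,j .
\label{st}
\ee

Next consider the three standard moves on planar bicoloured graphs, together with their inverses.
\begin{itemize}
\item[(M1)] Switch the types of the four vertices of a square face, provided they are trivalent and alternately black and white.
\item[(M2)] Insert a bivalent vertex on an edge.
\item[(M3)] Split a vertex into two adjacent vertices of the same type, each keeping at least one of the old edges.
\end{itemize}
\emph{Provided the square in (M1) is flat, the multiplicities can be carried through each move so that $Z$, $\Phi$, the angle sums of the faces and the bounds $1\le m_e\le q-1$ are all preserved.}

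For (M2) and (M3) the set on the new edge is determined by the others, so $Z$ is unchanged. So is $\Phi$, by Eq.~(\ref{gid}). In (M3) a corner with angle $q-m-m'$, in units of $\pi/q$, is split into two with angles $q-m-m''$ and $m''-m'$. The angle sums are therefore unchanged.

For (M1), let the sides have multiplicities $a,b,c,d$ in cyclic order. Flatness means $a+b+c+d=q$. Exchange the multiplicities of opposite sides. Each outer multiplicity, such as $q-a-b$, is then replaced by its complement $q-c-d$, as the change of vertex type requires. The squares before and after the move are the two sides of Eq.~(\ref{EF}), whose condition is exactly $a+b+c+d=q$. Hence $Z$ is unchanged. The outer multiplicities form two complementary pairs, so $\Phi$ is unchanged. Finally, the face across side $a$ has angles $b$ and $d$ at the ends of that side, and the move only exchanges them. The same holds for the other sides.

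\section{The homogeneous honeycomb lattice}
\label{hc}

Give the three edge directions of the honeycomb lattice positive multiplicities $a,b,c$ with $a+b+c=q$. Let $Z_{L,L'}$ count the colourings of a parallelogram of $L\times L'$ unit cells. Any two parallelograms tile a common larger one. Eq.~(\ref{cut}) then shows that $(LL')^{-1}\log Z_{L,L'}$ converges to a limit $\sigma(a,b,c)$, and that
\be
\log Z_{L,L'}=\sigma(a,b,c)\,LL'+O(L+L').
\label{sigma}
\ee
By cutting into parallelograms, any region with a relatively small boundary has entropy $\sigma/2$ per vertex. In particular $\sigma$ is symmetric in its arguments. In this section we show that
\be
e^{\sigma(a,b,c)}=g(a)\,g(b)\,g(c).
\label{hcres}
\ee

\subsection{A relation between four entropies}

Let $a+b+c+d=q$ with all four terms positive. Choose labels $\alpha<\alpha'<y<z$ with successive differences $a,b,c$. Take $3M$ levels, in three zones of $M$ levels each. Give the zones the $\alpha$-labels $(\alpha,\alpha',\alpha')$ and the $\beta$-labels $(y,y,z)$. A block of $M^2$ rungs $t_i$ exchanges the $\alpha$-labels of zones 1 and 2. A block of $M^2$ rungs $s_i$ exchanges the $\beta$-labels of zones 2 and 3. By Eq.~(\ref{st}), the two blocks can be applied in either order with the same result.

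Each block is a diamond of rungs in a brick-wall pattern. Its part in one zone is a triangular piece of a homogeneous honeycomb lattice with $M^2$ vertices. The multiplicities in the four triangles are as follows:
\begin{center}
\begin{tabular}{l|cc|cc}
 & \multicolumn{2}{c|}{$t$-block} & \multicolumn{2}{c}{$s$-block}\\
 & zone 1 & zone 2 & zone 2 & zone 3\\ \hline
$t$ first & $(a,b,c+d)$ & $(a,b,c+d)$ & $(a+b,c,d)$ & $(b,c,a+d)$\\
$s$ first & $(a,b,c+d)$ & $(a,b+c,d)$ & $(b,c,a+d)$ & $(b,c,a+d)$
\end{tabular}
\end{center}
Cutting the triangles apart changes $\log Z$ by $O(M)$. Letting $M\to\infty$ gives
\be
\sigma(a,b,c+d)+\sigma(a+b,c,d)=\sigma(a,b+c,d)+\sigma(b,c,a+d).
\label{cocycle}
\ee
By Eq.~(\ref{gid}), $\log[g(a)g(b)g(c)]$ obeys the same relation. With $a=1$, Eq.~(\ref{cocycle}) expresses $\sigma(b+1,c,d)$ through values whose first argument is $1$ or $b$. By induction and symmetry, it is therefore enough to prove Eq.~(\ref{hcres}) for the multiplicities $(1,m,q-1-m)$ with $1\le m\le(q-1)/2$.

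\subsection{The multiplicities $(1,m,q-1-m)$}
\label{upper}

Let ${\cal F}_m$ be the space of $m$ fermions with $q$ colours, with operators $\psi_c^\dagger,\psi_c$ and orthonormal basis $|S\rangle$, $|S|=m$. Put $p=(m+1)/2$. On ${\cal F}_m\otimes\mathbb C^q$ define
\be
{\cal P}=\sum_{c,c'}\psi_c^\dagger\psi_{c'}\otimes|c'\rangle\langle c|,\qquad
R(\zeta)=\zeta-p+1-{\cal P}.
\ee
We have $1-{\cal P}=K^\dagger K$, where $K=\sum_c\psi_c^\dagger\otimes\langle c|$ maps onto ${\cal F}_{m+1}$ and $KK^\dagger=m+1$. So $R(\zeta)$ is a normal operator with eigenvalues $\zeta\pm p$.

Transposing the second factor turns ${\cal P}$ into $JJ^\dagger$, where $J=\sum_c\psi_c^\dagger\otimes|c\rangle$ acts on ${\cal F}_{m-1}$ and $J^\dagger J=q-m+1$. So the partial transpose $R^t(\zeta)$ is normal too, with eigenvalues $\zeta-p+1$ and $\zeta-q+p-1$.

For a row of $N$ sites, define operators on $(\mathbb C^q)^{\otimes N}$ by
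\be
T_{S'S}(\zeta)=\langle S'|R_N(\zeta)\cdots R_1(\zeta)|S\rangle .
\ee
The element $\langle S',j|R(p)|S,i\rangle$ equals $\pm1$ if $S\cup\{i\}=S'\cup\{j\}$ is a set of $m+1$ colours, and it vanishes otherwise. Apart from its sign, it counts the colourings of a unit cell whose inner edge has multiplicity $q-1-m$.

The sign is $(-1)^m$ times that of the permutation taking the word $(S,i)$ to $(j,S')$, with sets written in increasing order. Along a row, these permutations turn $(S,i_1,\dots,i_N)$ into $(j_1,\dots,j_N,S')$, each by rearranging a contiguous block of distinct letters. Their product has the parity of the total number of inversions in these two words. Hence the matrix $|T_{S'S}(p)|$ of absolute values differs from $T_{S'S}(p)$ only by diagonal sign matrices on the left and right, and it has the same operator norm. Furthermore, $Z_{N,N'}$ is the sum of all entries of $\big(\sum_{S,S'}|T_{S'S}(p)|\big)^{N'}$.

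To bound the norm we introduce
\be
\kappa(\zeta)=q\,\frac{\Gamma\big(1+\frac{p-\zeta}{q}\big)\,\Gamma\big(1+\frac{\zeta-p+1}{q}\big)}{\Gamma\big(\frac{p+\zeta}{q}\big)\,\Gamma\big(1-\frac{\zeta+p-1}{q}\big)},
\ee
which solves the inversion relations
\be
\kappa(\zeta)\kappa(-\zeta)=p^2-\zeta^2,\qquad
\kappa(\zeta)\kappa(q-\zeta)=(\zeta-p+1)(q-\zeta-p+1).
\label{inv}
\ee
In the strip $0\le\mathrm{Re}\,\zeta\le q/2$ it has no zeros or poles. By Stirling's formula, $|\kappa(\zeta)|/(1+|\zeta|)$ is bounded above and below there.

Eq.~(\ref{inv}) shows that $\|R(\zeta)\|=|\kappa(\zeta)|$ on the left edge of the strip, and that $\|R^t(\zeta)\|=|\kappa(\zeta)|$ on the right edge. The transpose of $T_{S'S}$ is obtained by replacing each $R$ by $R^t$. Therefore $\|T_{S'S}(\zeta)\|\le|\kappa(\zeta)|^N$ on both edges. The function $T_{S'S}/\kappa^N$ is bounded and analytic in the strip, so by the three-lines theorem the inequality holds throughout, and in particular at $\zeta=p$. We conclude that
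\be
Z_{N,N'}\le q^N\big(4^q\kappa(p)^N\big)^{N'},
\ee
and hence $\sigma(1,m,q-1-m)\le\log\kappa(p)$.

For the opposite inequality, we show in Appendix~\ref{bethe} that when $N$ is a multiple of $2q$, the matrix $\sum_ST_{SS}(p)$ has an eigenvalue $\Lambda>0$ with
\be
\liminf_{N\to\infty}N^{-1}\log\Lambda\ge\log\kappa(p).
\label{lower}
\ee
The absolute values of the entries of its $N'$th power sum to at least $\Lambda^{N'}$ and to at most $Z_{N,N'}$. With Eq.~(\ref{sigma}), this gives $\sigma(1,m,q-1-m)\ge\log\kappa(p)$.

Finally, $\kappa(p)$ equals the gamma-function ratio in Eq.~(\ref{gid}). This completes the proof of Eq.~(\ref{hcres}). Eq.~(\ref{sigma}) now says that a parallelogram of side $\ell$ has $\Delta=O(\ell)$. By Eq.~(\ref{coarse}) with $\eta=1$, any finite set $B$ of vertices of a homogeneous honeycomb lattice satisfies
\be
\Delta(B)=O\big(|B|^{2/3}|\partial B|^{1/3}\big).
\label{step1}
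\ee

\section{General flat lattices}
\label{general}

\subsection{Inhomogeneous honeycomb lattices}

Label the honeycomb vertices by integer triples $(i,j,k)$, black if $i+j+k=0$ and white if $i+j+k=1$. Neighbours differ in one index. Let $H$ be a parallelogram, given by restricting $j$ and $k$ to intervals of length at most $L$. Let it carry \emph{any} multiplicities for which its hexagons are flat. We show that
\be
\Delta(H)=O(L^{7/4}).
\label{step2}
\ee

First, there are integers $x_i,y_j,z_k$ such that the edges at $(i,j,k)$ along which $i$, $j$ and $k$ change have the respective multiplicities
\be
z_k-y_j,\qquad x_i+q-z_k,\qquad y_j-x_i .
\label{labels}
\ee
Indeed, at one vertex the multiplicities determine $(x,y,z)$ up to a common shift. Across an edge we fix the shift by keeping the two labels whose indices do not change. The mismatch after going round a hexagon is $\pm(\sum_e m_e-2q)$, which vanishes by Eq.~(\ref{flatness}). The row of vertices with a given $i$ is connected, so $x$ depends only on $i$, and likewise for $y$ and $z$. Positivity of the multiplicities means that $x_i<y_j<z_k<x_i+q$ at each vertex.

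Fix an integer $M\le L$ and delete a margin of $2M+2$ unit cells along each side, which changes $\Delta$ by $O(LM)$. Let $(i,j,k)$ be a remaining vertex, and let $i',j',k'$ differ from $i,j,k$ by less than $M$. Any two of these three indices occur together at a vertex of the original parallelogram, so $x_{i'}<y_{j'}<z_{k'}<x_{i'}+q$. Now divide each of the three label sequences into blocks of $M$ consecutive terms. Then each block contains at most $q$ different values. Also, all multiplicities (\ref{labels}) remain positive under any permutation within the blocks.

Next, exchanging two adjacent labels in a block changes $\Delta$ by $O(1)$. By the cyclic symmetry of Eq.~(\ref{labels}), it suffices to consider $x_i<x_{i+1}$. The rows of fixed $i$ are the levels of a ladder, with $\alpha_i=x_i$ and with $j-k$ increasing along the level. The edge from $(i,j,k)$ to $(i+1,j,k)$ is a rung $s_i$ that exchanges the $\beta$-labels $y_j$ and $z_k$.

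Attach an extra rung $t_i$ to the legs at the far end of rows $i$ and $i+1$. By Eq.~(\ref{st}) it can be moved to the near end without changing $Z$. The result is the graph with $x_i$ and $x_{i+1}$ exchanged, again with one extra rung. Adding or removing this rung changes $\log Z$ by $O(1)$. The change in $\Phi$ is also $O(1)$, because the two rows simply trade their multiplicities, except for $O(1)$ edges at the ends.

We can therefore sort all the blocks using $O(LM)$ exchanges. Afterwards each sequence changes value $O(L/M)$ times. Cutting between rows wherever a label changes leaves homogeneous pieces, with $O(L^2)$ vertices and $O(L^2/M)$ legs in total. Eq.~(\ref{step1}) and H\"older's inequality give
\be
\Delta(H)=O\big(LM+L^2M^{-1/3}\big).
\ee
Choosing $M$ of order $L^{3/4}$ proves Eq.~(\ref{step2}).

\subsection{Flat patches}

A \emph{flat patch} is a graph with multiplicities, drawn in a disc with its legs ending on the boundary, such that every vertex is connected to a leg and every internal face is flat. We show that a flat patch $H$ with $n$ legs satisfies
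\be
\Delta(H)=O(n^{2-1/9}).
\label{step3}
\ee

We use the following theorem of Postnikov \cite[Theorem~13.4 and Sec.~20]{postnikov}. The version without leaves is in Ref.~\cite[Sec.~7.1]{fwz}, and the construction of the graphs is reviewed in Ref.~\cite[Sec.~2]{kw}. Consider a bicoloured graph in a disc with $n$ legs, no vertices of degree one, and every vertex connected to a leg. Suppose that no sequence of moves (M1)--(M3) produces an internal face bounded by one or two edges. Then these moves transform it into the graph of a Le-diagram.

The graph of a Le-diagram is drawn in a Young diagram with at most $n$ rows and columns in total. Each row contains at most one ray, which runs from one of its boxes rightwards to the border. Each column contains at most one ray, which runs downwards to the border. The vertices lie where rays meet. A point where two rays cross is replaced by two adjacent vertices: a black one joined to the north and east, and a white one joined to the south and west. The only other vertices are at the starting points of rays.

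A flat patch satisfies the hypotheses of the theorem. It has no vertex of degree one, since $m_e\le q-1$. By Sec.~\ref{moves}, every graph obtained from it by moves is again a flat patch, with the same $\Delta$. All its angles are smaller than $\pi$, so each internal face has at least three corners.

We may thus assume that $H$ is the graph of a Le-diagram, with $O(n^2)$ vertices. Divide the Young diagram into cells of $\ell\times\ell$ boxes. Only $O(n)$ cells meet the border on which the rays end, or contain the start of a ray. In any other cell the rays pass straight through, so its vertices form a honeycomb parallelogram with flat faces and sides at most $\ell$. Eq.~(\ref{step2}) applies to these cells. Eq.~(\ref{coarse}) with $N=n^2$, $P=n$ and $\eta=1/4$ now gives Eq.~(\ref{step3}).

\subsection{Arbitrary regions and closed graphs}

Draw a flat lattice on its dual tiling, with vertices at the centroids of the tiles and edges passing through the midpoints of their sides. Superimpose a square grid of mesh $\ell$ in general position, with $\ell$ large compared with the tiles. The tiles come from a finite list that depends only on $q$. So the part of the lattice inside a square is a flat patch with $O(\ell)$ legs and of the order of $\ell^2$ vertices. By Eq.~(\ref{step3}) it has $\Delta=O(\ell^{2-1/9})$.

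There are $O(|A|/\ell^2)$ squares whose vertices all belong to $A$. A square that contains vertices both in and outside $A$ lies within a bounded distance of an edge of $\partial A$, so there are $O(|\partial A|)$ such squares. Eq.~(\ref{coarse}) with $N=|A|$, $P=|\partial A|$ and $\eta=1/9$ is then Eq.~(\ref{main}). Joining legs changes $\Delta$ by $O(|\partial A|)$, which is within the same bound because $|\partial A|\le q|A|$. This completes the proof of the main result.

For a periodic flat lattice the error term can be improved. Take a unit cell whose translations preserve the vertex types and the multiplicities. Tile a very large parallelogram with copies of one of $L\times L'$ cells, and apply Eqs.~(\ref{cut}) and (\ref{main}). This gives
\be
\log Z=LL'\sum_{e\in\mathrm{cell}}\log g(m_e)+O(L+L'),
\label{periodic}
\ee
where the implied constant may now depend on the unit cell. Eq.~(\ref{periodic}) holds with free boundaries and on the torus. It also holds for any bipartite planar closure, where it evaluates the Grassmann integral (\ref{grass}).

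\section{Applications}
\label{appl}

\emph{Honeycomb and square lattices.} The honeycomb lattice has $W^2=g(a)g(b)g(c)$. The square lattice is flat if every black vertex has multiplicities $a,b,c,d$ to the east, north, west and south, and then $W^2=g(a)g(b)g(c)g(d)$. With all multiplicities equal to one we recover the values of Refs.~\cite{baxter70,dcn}:
\be
W_{\rm hc}^2=g(1)^3\big|_{q=3}=\frac{3\,\Gamma^3(1/3)}{4\pi^2},\qquad
W_{\rm sq}=g(1)^2\big|_{q=4}=\frac{\Gamma^2(1/4)}{\sqrt2\,\pi^{3/2}} .
\ee
By Eq.~(\ref{flatness}), these are the only flat lattices with no multiple edges.

\emph{The unified formula.} By Eq.~(\ref{gid}), the right side of Eq.~(\ref{unif}) is $g(1)^2g(q-2)$. For every $q\ge3$, this is the growth rate per unit cell of the honeycomb lattice with multiplicities $(1,1,q-2)$. For $q=3$ it gives the honeycomb lattice, with $\nu=2$. Contracting the triangles of the 3-12 lattice is a bijection on colourings \cite{jof10}, which gives that lattice with $\nu=6$. For $q=4$ we have $g(2)=1$, so the same expression is the growth rate per vertex of the square lattice, with $\nu=1$. For $q=2$ we have $g(1)=1$, the trivial value for the chain. On the 4-8 lattice with $q=3$, the sum in Eq.~(\ref{flatness}) is $4/3$ for the squares and $8/3$ for the octagons. That lattice is not flat, so the local formula does not apply to it.

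\emph{The 4-6-12 lattice.} Take $q=6$. Put multiplicity 1 on the edges between squares and hexagons, 2 between squares and dodecagons, and 3 between hexagons and dodecagons. All faces are then flat, and
\be
W^2=g(1)g(2)g(3)=\frac{\Gamma(1/6)}{\Gamma(1/2)\,\Gamma(2/3)},\qquad W\approx1.523 .
\ee

\emph{The Penrose tiling.} Cut each kite and dart along its axis. Every half-tile is a triangle inscribed in a regular pentagon, with arcs $(1,2,2)$ for a half-kite and $(1,1,3)$ for a half-dart, in units of $2\pi/5$. The pentagons occur in two opposite orientations, which we call black and white. Adjacent triangles of opposite types have equal arcs on their common side. Adjacent triangles of the same type lie in one pentagon and have complementary arcs, so they can be merged by (M3). The dual graph is then an aperiodic flat lattice with $q=5$. Kites and darts have frequencies $\tau^{-1}$ and $\tau^{-2}$, where $\tau$ is the golden ratio \cite{gs}. For large discs, the growth rate per triangle is therefore given by
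\be
W^2=\left[\frac{\Gamma(1/5)}{\Gamma^2(3/5)}\right]^{1/\tau}\left[\frac{\Gamma(1/5)}{\Gamma(2/5)\,\Gamma(4/5)}\right]^{1/\tau^2},\qquad W\approx1.398 .
\ee

\emph{Many colours.} Let $q\to\infty$ with $\pi m/q\to\theta$. Eq.~(\ref{g}) and the reflection formula give
\be
\frac1q\log g(m)\to-\frac1\pi\int_0^\theta\log(2\sin t)\,dt .
\ee
This is the Lobachevsky term in the local formula for isoradial dimers \cite{kenyon,tiliere}. Eq.~(\ref{main}) is thus an interacting, finite-$q$ counterpart of that formula.

\section{Concluding remarks}
\label{remarks}

We have shown that on every flat lattice the number of edge colourings is, to leading exponential order, a product of the factors $g(m_e)$. This evaluates the dimer and fermionic representations of Ref.~\cite{jof11} on a large class of graphs, including aperiodic ones. It also provides the common derivation of Eq.~(\ref{unif}) that was asked for there.

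Two questions remain open. First, the exponent $1/19$ in Eq.~(\ref{main}) comes from repeated coarse-graining and has not been optimized. In view of Eq.~(\ref{periodic}), the true error may be $O(|\partial A|)$ for all flat lattices. Second, the 4-8 lattice has $W\approx1.240$ \cite{jof10}, which exceeds $W_{\rm hc}\approx1.209$. It would be interesting to know whether $\prod_eg(m_e)$ is a lower bound on $Z$ for all bipartite planar graphs.

\appendix

\section{Proof of Eq.~(\ref{lower})}
\label{bethe}

Since the upper bound is already known, one eigenvalue of the right size is all we need. We construct a real solution of the nested Bethe equations, show that it belongs to an eigenvector, and estimate the eigenvalue.

\subsection{A real solution of the Bethe equations}

Existence proofs based on an action go back to Yang and Yang \cite{yy}; see also Ref.~\cite{koz}. The root densities that appear below are Sutherland's \cite{sutherland}.

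Let $2q$ divide $N$, so that the numbers $M_a=N(q-a)/q$ are even. For $1\le a\le q-1$, take $M_a$ real roots $\lambda^a_j$, symmetric about the origin. Level 0 consists of $N$ roots fixed at the origin, and level $q$ is empty. Define
\be
V_n(x)=\int_0^\infty e^{-n\omega/2}\,\frac{1-\cos\omega x}{\omega^2}\,d\omega ,
\ee
so that $V_0(x)=\pi|x|/2$ and $V_n'(x)=\arctan(2x/n)$ for $n>0$. We minimize
\be
Y=\sum_{a=1}^{q-1}\Big[\sum_{j,k}V_1(\lambda^{a-1}_j-\lambda^a_k)-\sum_{j<k}(V_0+V_2)(\lambda^a_j-\lambda^a_k)\Big]
\ee
over symmetric configurations. With $\mu_a(\omega)=\sum_j\cos\omega\lambda^a_j$ and $t=e^{-\omega/2}$, we have
\be
Y=\int_0^\infty\frac{{\cal Q}(\mu)-{\cal Q}(M)}{\omega^2}\,d\omega,\qquad
{\cal Q}(x)=\sum_{a=1}^{q-1}\Big[\frac{1+t^2}{2}\,x_a^2-t\,x_{a-1}x_a\Big],\quad x_0=N .
\ee
The Hessian of ${\cal Q}$ has eigenvalues $1+t^2-2t\cos(\pi k/q)$ for $1\le k\le q-1$, all of which lie in $[\sin^2(\pi/q),4]$. Its minimum is at $x_a=N\hat\rho_a(\omega)$, where
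\be
\hat\rho_a(\omega)=\frac{\sinh((q-a)\omega/2)}{\sinh(q\omega/2)}
\quad\mbox{is the Fourier transform of}\quad
\rho_a(\lambda)=\frac{q^{-1}\sin(\pi a/q)}{\cosh(2\pi\lambda/q)-\cos(\pi a/q)} .
\ee
Note that $M_a-N\hat\rho_a(\omega)$ vanishes to second order at $\omega=0$, so we may complete the square under the integral. Let $n_a(x)$ be the number of roots of level $a$ below $x$. By Plancherel's theorem, $Y$ minus a constant independent of the roots lies between two positive multiples of
\be
D=\sum_{a=1}^{q-1}\int_{-\infty}^\infty\Big(n_a(x)-N\int_{-\infty}^x\rho_a\Big)^2dx ,
\ee
where the multiples depend only on $q$.

Since $D\to\infty$ when a root goes to infinity, $Y$ attains its minimum. For comparison, place the $j$th root where $N\int_{-\infty}^x\rho_a=j-\frac12$. The integrand of $D$ is then at most $1/4$, and it decays exponentially outside an interval of length $O(\log N)$. Hence $D=O(\log N)$ for this configuration, and so also at a minimizer. It follows that at a minimizer the measures $N^{-1}\sum_j\delta_{\lambda^a_j}$ converge weakly to $\rho_a(\lambda)\,d\lambda$.

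As a function of the $M_a/2$ free parameters at each level, $Y$ is a smooth function minus a positive combination of absolute values of nonzero linear forms. None of these forms can vanish at a minimum, because that would produce a concave kink. So the roots within a level are distinct, and by symmetry they are nonzero. By symmetry again, the full gradient of $Y$ vanishes:
\be
\sum_{b=a\pm1}\sum_k\arctan 2(\lambda^a_j-\lambda^b_k)-\sum_k\arctan(\lambda^a_j-\lambda^a_k)=\frac\pi2\sum_{k\ne j}\mathrm{sgn}(\lambda^a_j-\lambda^a_k).
\ee
The right side is an odd multiple of $\pi/2$. Put $P_a(s)=\prod_j(s-i\lambda^a_j)$, so that $P_0=s^N$ and $P_q=1$. Exponentiating, we obtain the Bethe equations
\be
P_{a-1}(s+\tfrac12)P_{a+1}(s+\tfrac12)P_a(s-1)+P_{a-1}(s-\tfrac12)P_{a+1}(s-\tfrac12)P_a(s+1)=0
\label{bae}
\ee
at every zero $s$ of $P_a$, for $1\le a\le q-1$. These $P_a$ are even polynomials with simple imaginary zeros, and they are positive on the real axis.

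\subsection{From the roots to an eigenvalue}

Let $\mathrm{Wr}(\varphi_1,\dots,\varphi_k)(s)=\det\big[\varphi_i(s+\frac{k+1}{2}-j)\big]_{i,j=1}^k$. We first show that there are polynomials $\varphi_1,\dots,\varphi_q$ with
\be
\mathrm{Wr}(\varphi_1,\dots,\varphi_k)=P_{q-k},\qquad 1\le k\le q .
\label{wr}
\ee
Statements of this type are due to Mukhin and Varchenko \cite{mv}; we include a proof.

Start with $\varphi_1=P_{q-1}$. Suppose that $\varphi=(\varphi_1,\dots,\varphi_k)$ has been found for some $k<q$, and put $a=q-k$. Let $h(s)$ be the vector of signed maximal minors of the $k\times(k-1)$ matrix with columns $\varphi(s+r)$, $r=\frac k2-1,\dots,1-\frac k2$. Choose the overall sign so that $h_k=P_{a+1}$. Then $h(s)\cdot\varphi(s+r)=0$ for these $r$, while $h(s)\cdot\varphi(s\pm\frac k2)$ equals $P_a(s\pm\frac12)$ up to sign. We look for a rational vector $c(s)$ with
\be
c(s+\tfrac12)-c(s-\tfrac12)=\frac{P_{a-1}(s)\,h(s)}{P_a(s+\frac12)P_a(s-\frac12)} .
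\label{cdiff}
\ee

Let $s_0$ be a zero of $P_a$. The matrix defining $\mathrm{Wr}(\varphi)(s_0)$ is singular, and it has rank $k-1$ because $P_{a+1}(s_0\pm\frac12)\ne0$. Both vectors $h(s_0\pm\frac12)$ annihilate its columns, so they are proportional. The right side of Eq.~(\ref{cdiff}) has at most simple poles at $s_0\pm\frac12$. By Eq.~(\ref{bae}) the two residues cancel in the $k$th component, and hence in every component. So Eq.~(\ref{cdiff}) has a rational solution whose only poles are simple poles at the points $s_0$, with residues proportional to $h(s_0-\frac12)$.

Now set $\varphi_{k+1}(s)=c(s-\frac{k-1}{2})\cdot\varphi(s)$. Its residues are proportional to $h(s_0-\frac12)\cdot\varphi(s_0+\frac{k-1}2)=\pm P_a(s_0)=0$, so it is a polynomial. Eq.~(\ref{cdiff}) and the orthogonality relations for $h$ give
\be
\varphi_{k+1}(s+r)=c(s-\tfrac12)\cdot\varphi(s+r)\pm\delta_{r,k/2}\,\frac{P_{a-1}(s)}{P_a(s-\frac12)},\qquad r=\tfrac k2,\dots,-\tfrac k2 .
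\ee
A row operation shows that the new Wronskian is $\pm P_{a-1}$. After adjusting the sign of $\varphi_{k+1}$, this proves Eq.~(\ref{wr}).

The transfer matrices of the homogeneous $gl_q$ chain are
\be
B_m(u)=\mathrm{Tr}_{{\cal F}_m}\big[(1+{\cal P}_N/u)\cdots(1+{\cal P}_1/u)\big],
\ee
so that $B_m(-1)=\sum_ST_{SS}(p)$. We use the following consequence of Ref.~\cite[Theorem~6.3 and Proposition~3.5]{mtv}, with all evaluation points set to zero. Let $f_1,\dots,f_q$ be polynomials such that $\det[f_i(u-j)]_{i,j=1}^q$ is a nonzero multiple of $u^N$. Let
\be
f(u)+\sum_{m=1}^q(-1)^m\Lambda_m(u)\,f(u-m)=0
\label{diffeq}
\ee
be the difference equation that they all satisfy. Then the $B_m(u)$ have a common eigenvector with eigenvalues $\Lambda_m(u)$.

By Eq.~(\ref{wr}), this applies to $f_i(u)=\varphi_i(u+\frac{q+1}2)$. Put $Q_a(u)=P_a(u+\frac a2)$, and let ${\sf D}$ be the shift $u\to u-1$. The usual factorization of a difference operator in terms of its partial Wronskians writes the operator in Eq.~(\ref{diffeq}) as $(1-\chi_1{\sf D})\cdots(1-\chi_q{\sf D})$. This gives
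\be
\Lambda_m(u)=\sum_{a_1<\dots<a_m}\ \prod_{k=1}^m\chi_{a_k}(u-k+1),\qquad
\chi_a(u)=\frac{Q_{a-1}(u+1)\,Q_a(u-1)}{Q_{a-1}(u)\,Q_a(u)} .
\label{eig}
\ee

\subsection{The size of the eigenvalue}

At $u=-1$ every term in Eq.~(\ref{eig}) is finite and nonnegative, because $N$ is even and $P_1,\dots,P_q$ are positive on the real axis. We keep only the term with $a_k=2k$, which is present since $2m\le q-1$. As the $P_a$ are even,
\be
\Lambda=\Lambda_m(-1)\ge\prod_{k=1}^m\frac{P_{2k}(1)}{P_{2k}(0)}=\prod_{k=1}^m\prod_j\big(1+(\lambda^{2k}_j)^{-2}\big)^{1/2}.
\ee
The function $\frac12\log(1+\lambda^{-2})$ is nonnegative and lower semicontinuous. Weak convergence of the root distributions, followed by Parseval's identity, therefore gives
\begin{align}
\liminf_{N\to\infty}\frac{\log\Lambda}{N}
&\ge\sum_{k=1}^m\int_0^\infty\hat\rho_{2k}(\omega)\,\frac{1-e^{-\omega}}{\omega}\,d\omega\nonumber\\
&=\int_0^\infty\frac{e^{-\omega}-e^{-(m+1)\omega}-e^{-(q-m)\omega}+e^{-q\omega}}{\omega\,(1-e^{-q\omega})}\,d\omega\nonumber\\
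&=\log\prod_{j=0}^\infty\frac{(qj+m+1)(qj+q-m)}{(qj+1)(qj+q)}\nonumber\\
&=\log\frac{\Gamma(1/q)}{\Gamma((m+1)/q)\,\Gamma(1-m/q)} .
\end{align}
The last expression is $\log\kappa(p)$, which proves Eq.~(\ref{lower}).

\end{document}
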